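# Smith inequalities in Heegaard Floer homology for every prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Smith inequalities for the Heegaard Floer homology of branched and unbranched cyclic covers of any prime degree $p$. In particular, the quotient of an $\mathbb F_p$-L-space by a finite $p$-group is an $\mathbb F_p$-L-space, and the knot Floer homology of a $p$-periodic knot is at least as large as that of its quotient. The main tool is a locality theorem for symplectic $\mathbb Z/p$-actions, whose proof uses only ordinary exact Floer theory.

## 1. Introduction

Throughout, $p$ is a prime, $G=\mathbb Z/p$, and Floer homology has coefficients in $k=\mathbb F_p$. Heegaard Floer signs are those of Abouzaid and Manolescu [AM], given by the Lie group spin structures on the Heegaard tori. For rational homology spheres and for knots in $S^3$, these are the usual groups.

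Petkova and Vértesi [PV] identified the link Floer homology of a closed-up tangle and its axis with the Hochschild homology of a bimodule. Tensor powers of the bimodule correspond to cyclic covers. This points to a basic question: does Heegaard Floer homology satisfy a Smith inequality for $p$-fold cyclic covers?

### Previous results

For $p=2$ much is known.

- Using the localization theorem of Seidel and Smith [SS], Hendricks treated the knot Floer homology of branched double covers and of 2-periodic knots [H1, H2]. See [HLS, Bo] for refinements.
- Lipshitz and Treumann [LT] treated further cases by Hochschild homology.
- Large [La] proved a more general localization theorem. It applies to unbranched double covers that lift to $\mathbb Z$-covers, and to freely 2-periodic knots [BP].
- Hendricks, Lidman and Lipshitz [HLL] treated $\widehat{HF}$ of double covers branched over null-homologous links. They asked whether that hypothesis is necessary.

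For odd $p$, Lidman and Manolescu [LM] treated unbranched covers between rational homology spheres, using Seiberg–Witten theory. Recently Bao, Lawson and Mak [BLM] proved a Lagrangian Smith inequality for odd $p$ when the normal data of the fixed locus are stably trivial. They expect it to give odd analogues of [H1, H2], but do not carry this out. Stable triviality fails in general for Heegaard surfaces of positive genus.

### New results

Consider a $G$-cover branched along an oriented 1-manifold $B$. For $g\in G$, let $B_g$ be the union of the components whose meridian has monodromy $g$.

**Theorem A.** *Let $\tilde Y\to Y$ be a $p$-fold cyclic cover of closed connected oriented 3-manifolds, branched along an oriented link $B$.*

*(a) Suppose that $B\ne\emptyset$ and every $B_g$ vanishes in $H_1(Y;\mathbb Q)$. Let $\mathfrak s\mapsto\tilde{\mathfrak s}$ be the lifting map on $\mathrm{Spin}^c$ structures (§5.1). Then for every $\mathfrak t$,*
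$$\sum_{\tilde{\mathfrak s}=\mathfrak t}\dim\widehat{HF}(Y,\mathfrak s)\le\dim\widehat{HF}(\tilde Y,\mathfrak t).$$
*In particular $\dim\widehat{HF}(Y)\le\dim\widehat{HF}(\tilde Y)$.*

*(b) If $B=\emptyset$, then $\dim\widehat{HF}(Y)\le p\cdot\dim\widehat{HF}(\tilde Y)$.*

The homological condition in (a) is automatic when $Y$ is a rational homology sphere. So the question of [HLL] is settled for these manifolds. The condition cannot be omitted in general (Remark 8). The constant in (b) is optimal, as $S^3\to L(p,1)$ shows.

**Corollary B.** *(a) Let a finite $p$-group $\Gamma$ act smoothly on a rational homology sphere $Y$, preserving orientation. If $Y$ is an $\mathbb F_p$-L-space, so is $Y/\Gamma$.*

*(b) The cyclic branched covers of a knot $K\subset S^3$ satisfy $\dim\widehat{HF}(\Sigma_n(K))\le\dim\widehat{HF}(\Sigma_{pn}(K))$ for all $n\geq1$.*

Part (a) is the behaviour predicted by the L-space conjecture; see the discussion in [HLL].

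**Theorem C.** *Let $\tilde K\subset S^3$ be a $p$-periodic knot with quotient $K$, and let $\lambda>0$ be its linking number with the axis. Then for every Alexander grading $i$,*
$$\dim\widehat{HFK}(K,i)\le\sum_{j=0}^{p-1}\dim\widehat{HFK}\Big(\tilde K,\;pi+\tfrac{(p-1)(\lambda-1)}2+j\Big).$$
*Hence $\dim\widehat{HFK}(K)\le\dim\widehat{HFK}(\tilde K)$. If instead $\tilde K$ is freely $p$-periodic, then $\dim\widehat{HFK}(S^3/G,K)\le p\cdot\dim\widehat{HFK}(\tilde K)$.*

For $p=2$, Theorem C is due to [H2, HLS, Bo, BP].

These results come from one statement about sutured Floer homology [Ju]. For a finite-dimensional $k[G]$-module $V$, let $\tau(V)$ be the number of non-free indecomposable summands. Then $\tau(V)=\dim H_j(G;V)$ for all $j\ge1$. Thus $\tau$ is subadditive in short exact sequences, and $\tau(V)\le\dim V$.

**Theorem D.** *Let $(Y,\gamma)$ be a connected balanced sutured manifold. Let $(\tilde Y,\tilde\gamma)$ be a connected $p$-fold cyclic cover, branched along a possibly empty union $B$ of arcs running from $R_-$ to $R_+$. Suppose every $B_g$ vanishes in $H_1(Y,\partial Y;\mathbb Q)$. Then for every $G$-invariant $\mathfrak t$,*
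$$\sum_{\tilde{\mathfrak s}=\mathfrak t}\dim SFH(Y,\gamma,\mathfrak s)\le\tau\big(SFH(\tilde Y,\tilde\gamma,\mathfrak t)\big).$$

For example, take $B=\emptyset$ and $Y$ a knot exterior. This shows that $\dim\widehat{HFK}$ does not decrease when a null-homologous knot is lifted to its $p$-fold cyclic branched cover.

### Method

Theorem D follows from Theorem 6, which extends Large's inequality to all primes for closed Lagrangians. As in [La], we compare the given action with the cyclic permutation of $F^p$, where $F$ is the fixed locus.

The new step is to use the Liouville flow of $F$ to squeeze all fixed intersection points into a tiny action window, changing nothing outside a small neighbourhood of $F$. Strips between those points then cannot leave the neighbourhood. The remaining generators lie in free orbits and are negligible. We prove rank inequalities and do not construct localization spectral sequences.

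## 2. Borel Betti numbers

### 2.1. Conventions

A *convex manifold* is an exact symplectic manifold $(M,d\theta)$ with a compatible almost complex structure $J$ and an exhausting, weakly plurisubharmonic function $\varphi$ that is nondecreasing along the Liouville vector field. Stein manifolds and completed Liouville domains are examples. The class is closed under products, finite covers and taking fixed loci.

We use standard Floer theory [Se] for closed exact Lagrangians $L_0,L_1\subset M$. If $p$ is odd, the Lagrangians are spin and complexes are $\mathbb Z/2$-graded. Almost complex structures are time-dependent and equal to $J$ outside a compact set. On a product we also allow compactly supported perturbations of products of such structures; the maximum principle then applies factor by factor.

Write $\theta|_{L_i}=dh_i$. The action of an intersection point is $\mathcal A=h_1-h_0$, and a strip lowers the action by its energy. A *window* is the subquotient complex spanned by the generators with action in an interval. Changing the almost complex structure induces an action-filtered homotopy equivalence, canonical up to filtered homotopy.

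The complex splits over the set $\Pi(L_0,L_1)$ of components of the space of paths from $L_0$ to $L_1$. For $S\subset\Pi(L_0,L_1)$, write $HF(L_0,L_1;S)$ for the corresponding summand.

A *$G$-pair* $X=(M,L_0,L_1)$ consists of such data and an action of $G$ preserving $\theta,J,\varphi$, subject to the following conditions.

- Each component of $L_i$ is invariant and has connected nonempty fixed set.
- The fixed sets $\ell_i=L_i^G$ lie in a single component $F$ of $M^G$.
- If $p$ is odd, the spin structures are invariant up to isomorphism.

For odd $p$ the action lifts uniquely to the spin structures. So $G$ acts on $HF(L_0,L_1)$ by pushforward followed by continuation. Let $N$ be the normal bundle of $F$ in $M$, and $N_i$ that of $\ell_i$ in $L_i$.

### 2.2. The numbers $b_n$

We use finite approximations to the Borel construction, as in [Ca]. Let $n\ge3$ be odd, and let $E=S^n$ carry a free linear action of $G$. Choose an invariant self-indexing Morse function $f$ on $E$ with one critical orbit of each index $0,\dots,n$. For $\kappa>0$, let $E_\kappa\subset T^*E$ be the graph of $\kappa\,df$. A critical point $e\in E\cap E_\kappa$ then has action $\kappa f(e)$.

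Since $G$ acts freely on $T^*E$, invariant regular almost complex structures exist. For such a choice, $W=CF(E,E_\kappa)$ is a complex of free $k[G]$-modules of rank one in degrees $0,\dots,n$, with the homology of $S^n$. It is therefore the beginning of a free resolution of $k$. Denoting coinvariants by a subscript $G$, we get
$$(n-1)\tau(V)\le\dim H\big((V\otimes W)_G\big)\le(n-1)\tau(V)+2\dim V.\tag{1}$$

Let $X$ be a $G$-pair and let $S\subset\Pi(L_0,L_1)$ be invariant. The diagonal action on $M\times T^*E$ is free. Using invariant regular data, define
$$C_n=CF(L_0\times E,\,L_1\times E_\kappa;\,S),\qquad b_n(X,S)=\dim H\big((C_n)_G\big).$$
The complex $(C_n)_G$ is a summand of an ordinary Floer complex in $(M\times T^*E)/G$. Hence $b_n$ is independent of the choices, and is unchanged when either $L_i$ is moved by an equivariant Hamiltonian isotopy.

A small such isotopy makes $L_0$ and $L_1$ transverse, in three moves:

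1. Make $\ell_0$ and $\ell_1$ transverse in $F$.
2. Rotate the normal directions by a small $e^{i\epsilon}$ at each fixed intersection point.
3. Perturb generically in the free locus.

Assume transversality for the rest of this section.

**Lemma 1.** *If $Q$ is a window of $C_n$ and $H(Q)$ is a free $k[G]$-module, then the natural map $H(Q)_G\to H(Q_G)$ is an isomorphism.*

*Proof.* Choose a $k[G]$-linear map $H(Q)\to Q$ selecting cycles. Its cone $P$ is acyclic. Using the action, $P$ has a finite filtration whose quotients are free with zero differential. So $\mathrm{Hom}_G(P,-)$ preserves acyclicity, and $P$ is contractible over $k[G]$. Thus $H(Q)\to Q$ is a homotopy equivalence over $k[G]$. ∎

**Lemma 2.** *Let $V=HF(L_0,L_1;S)$. Then $b_n(X,S)\le(n-1)\tau(V)+2\dim V$.*

*Proof.* Take $\kappa$ larger than the oscillation of $\mathcal A$ on $L_0\cap L_1$. Then filtering generators $(x,e)$ by the index of $e$ is a filtration by action. The first page of its spectral sequence, with its differential and $G$-action, is independent of the almost complex structure.

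Compute this page with a product structure that is invariant on $T^*E$, though not necessarily on $M$. By the Künneth formula it is $V\otimes W$, with the diagonal action. This is free in each filtration degree. By Lemma 1, the first page for $(C_n)_G$ is $(V\otimes W)_G$. Now apply (1). ∎

If instead $\kappa$ is small, depending on $n$, then $C_n$ is filtered by $\mathcal A(x)$. The graded piece $Q_c$ at level $\mathcal A(x)=c$ is a window.

**Lemma 3.** *Suppose there are $m$ intersection points of action $c$ with class in $S$, none of them fixed. Then $\dim H((Q_c)_G)=2m/p$.*

*Proof.* With a product structure, no nonconstant strip in $M$ contributes to $Q_c$ or to its continuation maps. So $H(Q_c)=k^m\otimes H_*(S^n)$, where $G$ permutes the $m$ generators freely, up to sign. Apply Lemma 1. ∎

**Lemma 4.** *Let $\ell_0,\ell_1$ be closed connected exact Lagrangians in a connected convex manifold $F$, spin if $p$ is odd. Let $G$ permute the factors of $X=(F^p,\ell_0^p,\ell_1^p)$ cyclically. Then for $s\in\Pi(\ell_0,\ell_1)$,*
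$$b_n\big(X,\{(s,\dots,s)\}\big)=n\dim HF(\ell_0,\ell_1;s)+O(1).$$

*Proof.* Use the same regular structure on each factor $F$, and an invariant regular one on $T^*E$. The product is regular and invariant. So $C_n=C^{\otimes p}\otimes W$, where $C=CF(\ell_0,\ell_1;s)$.

On basis elements of $C^{\otimes p}$, the action agrees up to sign with the Koszul cyclic permutation. For odd $p$ these two actions are conjugate. Indeed, they differ by a cocycle with values in the group $D$ of diagonal $\pm1$ chain automorphisms, and $H^1(G;D)=0$.

A quasi-isomorphism $H(C)\to C$ therefore gives an equivariant quasi-isomorphism $H(C)^{\otimes p}\to C^{\otimes p}$. The functor $(-\otimes W)_G$ preserves it, since $W$ is bounded and free. Finally, $H(C)^{\otimes p}$ is the sum of a free module and $\dim H(C)$ trivial modules. Apply (1). ∎

## 3. The locality theorem

Let $X,X'$ be $G$-pairs, with $L_0$ and $L_1$ connected. A *normal equivalence* $X'\to X$ consists of the following data.

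- A finite covering $q:F'\to F$ with $q^*\theta=\theta'$ on $F'$. It must map $\ell_0'$ diffeomorphically onto $\ell_0$ and satisfy $\ell_1'=q^{-1}(\ell_1)$.
- An isomorphism $\Theta:N'\to q^*N$ of complex $G$-bundles.
- For $i=0,1$, a homotopy over $\ell_i'$ from $\Theta(N_i')$ to $q^*N_i$ through invariant totally real subbundles. For odd $p$, the resulting isomorphism $TL_i'|_{\ell_i'}\cong q^*TL_i$ must respect the spin structures.

Path lifting identifies $\Pi(\ell_0',\ell_1')$ with $\Pi(\ell_0,\ell_1)$.

**Theorem 5.** *Let $X'\to X$ be a normal equivalence. Let $S\subset\Pi(L_0,L_1)$ and $S'\subset\Pi(L_0',L_1')$ be invariant sets with the same preimage in $\Pi(\ell_0,\ell_1)$. Then $b_n(X,S)-b_n(X',S')$ is bounded independently of $n$.*

*Proof.* All choices in Steps 1–3 are independent of $n$.

**Step 1: identifying neighbourhoods.** By polar decomposition we may assume that $\Theta$ is unitary and that the homotopies are through Lagrangian subbundles. The equivariant symplectic neighbourhood theorem gives an equivariant symplectic covering $\psi$, from a tubular neighbourhood of $F'$ to one of $F$, which extends $q$ and induces $\Theta$.

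We move each $L_i'$ separately until it agrees with $\psi^{-1}(L_i)$ near $\ell_i'$. The given homotopy is induced by a path of equivariant unitary automorphisms of $N'|_{\ell_i'}$. This path is generated by invariant fibrewise quadratic forms. Extend these forms to compactly supported invariant Hamiltonians whose values and first derivatives vanish along $F'$. The resulting isotopy fixes $F'$ and makes $L_i'$ tangent to $\psi^{-1}(L_i)$ along $\ell_i'$.

Now work in an equivariant Weinstein neighbourhood of $L_i'$. Near $\ell_i'$, the Lagrangian $\psi^{-1}(L_i)$ is the graph of an invariant closed 1-form vanishing along $\ell_i'$. This form has an invariant primitive. Cutting off the primitive gives the required isotopy.

Choose a compact sublevel set $F_0$ of $\varphi|_F$ containing $\ell_0\cup\ell_1$ in its interior. Let $U$ be a sufficiently small invariant open neighbourhood of $F_0$ in $M$, and let $U'=\psi^{-1}(U)$. We may assume the following.

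(i) The map $\psi$ sends $L_0'\cap U'$ diffeomorphically to $L_0\cap U$, and $L_1'\cap U'=\psi^{-1}(L_1\cap U)$. It respects the spin structures.

(ii) We have $\psi^*\theta=\theta'$ on $U'$, and $h_i'=h_i\circ\psi$ on $L_i'\cap U'$.

(iii) A path in $U'$ from $L_0'$ to $L_1'$ has class in $S'$ if and only if its image has class in $S$.

Property (i) holds by construction. For (ii), the form $\psi^*\theta-\theta'$ is closed and restricts to zero on $F'$, so it has an invariant primitive near $F'$. Add the differential of a cutoff of this primitive to $\theta'$, which does not affect Floer complexes. Then adjust $h_i'$ by a constant on each component. For (iii), deform the path into $F'$ within the tubular neighbourhood.

These properties persist if we move $L_i$ by an equivariant Hamiltonian isotopy compactly supported in $U$, and move $L_i'$ by its lift.

Make both pairs transverse as in §2.2. Perform the first two moves inside $U$ and lift them. Perform the third separately in $M$ and $M'$, away from the fixed loci. Then shrink $U$ so that (i)–(iii) still hold and every intersection point in $U$ is fixed.

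**Step 2: an energy barrier.** Choose compact invariant neighbourhoods
$$F_0\subset\operatorname{int}U_0,\qquad U_0\subset\operatorname{int}U_1,\qquad U_1\subset U.$$
The shell $Z=U_1\setminus\operatorname{int}U_0$ contains no intersection point. Denote preimages under $\psi$ by primes. Modify $J'$ invariantly on a compact set so that it equals $\psi^*J$ near $U_1'$.

There is $\hbar>0$ with the following property. Let $v$ be a strip in $M$ with limits outside $Z$. Suppose that on $v^{-1}(Z)$ it is $J$-holomorphic with boundary on $L_0$ and $L_1$. If $v$ meets both $U_0$ and $M\setminus U_1$, then
$$\int_{v^{-1}(Z)}v^*d\theta\ge\hbar.\tag{2}$$

Indeed, $v$ passes through a fixed compact subset of $\operatorname{int}Z$ separating $U_0$ from $M\setminus U_1$. Balls of a fixed small radius about points of this subset lie in $Z$ and meet at most one $L_i$. The monotonicity lemma with Lagrangian boundary conditions [Si] gives (2). Decrease $\hbar$ so that the same holds in $M'$.

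The constant $\hbar$ depends only on the geometry in the shells. It is unaffected by any later change inside $\operatorname{int}U_0$ or $\operatorname{int}U_0'$.

**Step 3: squeezing.** Let $\rho_t$ be the time $-t$ Liouville flow of $F$. For $t\ge0$ it maps $F_0$ into itself and satisfies $\rho_t^*\theta=e^{-t}\theta$. So $\rho_t(\ell_i)$ is an exact Lagrangian isotopy within $F_0$.

Extend its generating Hamiltonians to invariant functions on $M$ supported in $\operatorname{int}U_0$. The resulting isotopy of $L_i$ has fixed sets $\rho_t(\ell_i)$. Since $\ell_i$ is connected, the oscillation of $h_i$ on the fixed set is multiplied by $e^{-t}$.

Do this for $i=0,1$ with $t$ large, and lift both isotopies to $M'$. After adding the same constant to $h_i$ and $h_i'$, every fixed intersection point has $|\mathcal A|<\hbar/4$.

New intersection points may have appeared in $U_0\setminus F$. Restore transversality by a small equivariant perturbation in $\operatorname{int}U_0$. Then apply a small invariant Hamiltonian that is constant near the fixed intersection points and supported close to them. This shifts their actions, so we can arrange that no fixed intersection point has the same action as a non-fixed one, in either $M$ or $M'$. Lift both perturbations.

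Choose $a\in(\hbar/4,\hbar/2)$ such that $\pm a$ are not action values. Let $m$ and $m'$ be the total numbers of intersection points in $M$ and $M'$.

**Step 4: comparing the complexes.** Fix $n$ and take $\kappa$ sufficiently small. Let $J_E$ be a fixed invariant structure on $T^*E$. Choose an invariant regular structure on $M\times T^*E$ that equals $J\oplus J_E$ outside small neighbourhoods of the generators. This is possible because the action is free and every nonconstant strip passes through those neighbourhoods.

The structure is a product over $Z$. So (2) applies to the $M$-component of any strip, and the integral in (2) is at most the energy of the strip.

Consider the window $(-a,a)$ of $C_n$. Its strips have energy less than $\hbar$. It therefore splits equivariantly as
$$C^{\rm in}\oplus C^{\rm out},$$
where the summands are spanned by the generators over $U_0$ and over $M\setminus U_1$ respectively. Strips of $C^{\rm in}$ stay over $U_1$, and strips of $C^{\rm out}$ stay over $M\setminus U_0$.

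All generators over fixed points lie in $C^{\rm in}$. So $C^{\rm out}$, the part of $C_n$ below $-a$, and the part above $a$ are filtered by direct summands of pieces $Q_c$ to which Lemma 3 applies. The long exact sequences give
$$\big|\,b_n(X,S)-\dim H(C^{\rm in}_G)\,\big|\le 2m/p.\tag{3}$$

On $M'\times T^*E$, use the lifted structure over $U_1'$. Elsewhere use $J'\oplus J_E$, perturbed invariantly near the outer generators. The window $(-a,a)$ splits in the same way.

By (i)–(iii), $\psi$ gives a bijection between the inner generators. By (i), every strip over $U_1$ has a unique lift with its first boundary component on $L_0'\times E$. The other boundary component of this lift lies on $L_1'\times E_\kappa$. This gives a bijection between inner strips, which identifies their linearized operators.

Thus all strips in the window upstairs are regular. A further small invariant perturbation near the generators makes all strips regular without changing the counts in the window. Signs agree by (i), since for odd $p$ a spin structure on a free $G$-quotient is determined by its pullback.

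The two complexes $C^{\rm in}_G$ are therefore isomorphic. Applying (3) to both pairs gives
$$|b_n(X,S)-b_n(X',S')|\le 2(m+m')/p.\qquad∎$$

## 4. The Lagrangian Smith inequality

Let $I\subset\mathbb R[G]$ be the orthogonal complement of the invariants.

**Theorem 6.** *Let $X$ be a $G$-pair with $L_0,L_1$ connected. If $p$ is odd, fix spin structures on $\ell_0,\ell_1$. Suppose there are a finite connected covering $q:\hat F\to F$ that is trivial over each $\ell_i$, an integer $r\ge0$, and an isomorphism of complex $G$-bundles*
$$\Theta:(T\hat F\oplus\mathbb C^r)\otimes_{\mathbb R}I\longrightarrow q^*N\oplus(\mathbb C^r\otimes_{\mathbb R} I)$$
*with the following properties over $q^{-1}(\ell_i)$, for $i=0,1$.*

- *The image of $(T\ell_i\oplus\mathbb R^r)\otimes I$ is homotopic to $N_i\oplus(\mathbb R^r\otimes I)$ through invariant totally real subbundles.*
- *If $p$ is odd, the resulting isomorphism $(T\ell_i\oplus\mathbb R^r)^{\oplus p}\cong TL_i\oplus\mathbb R^{pr}$ respects the spin structures.*

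*Then for every $G$-fixed $t\in\Pi(L_0,L_1)$,*
$$\sum_{s\mapsto t}\dim HF(\ell_0,\ell_1;s)\le\tau\big(HF(L_0,L_1;t)\big).$$

*Proof.* Let $T$ be the completed punctured torus, with exact circles $a_0,a_1$ meeting once and carrying their Lie group spin structures. Its tangent bundle has a trivialization in which the tangent lines of each $a_i$ are constant. Multiply $X$ by $r$ copies of the $G$-pair $(T^p,a_0^p,a_1^p)$. This changes neither side of the inequality and reduces us to $r=0$.

Choose a component $\hat\ell_0$ of $q^{-1}(\ell_0)$, and let $c$ range over the components of $q^{-1}(\ell_1)$. Set
$$X'=\Big(\hat F^p,\ \hat\ell_0^{\,p},\ \bigsqcup_c c^p\Big),\qquad \theta'=\frac1p\sum_j \mathrm{pr}_j^*q^*\theta.$$
The fixed locus is the diagonal $\hat F$, with normal bundle $T\hat F\otimes I$. The hypothesis therefore gives a normal equivalence $X'\to X$.

Lifting paths and strips identifies $\Pi(\ell_0,\ell_1)$ with $\bigsqcup_c\Pi(\hat\ell_0,c)$, and identifies the corresponding Floer groups. Let $S'=\{(s,\dots,s):s\mapsto t\}$. Lemma 4, Theorem 5 and Lemma 2 give, in turn,
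$$\begin{aligned}n\sum_{s\mapsto t}\dim HF(\ell_0,\ell_1;s)&=b_n(X',S')+O(1)\\&=b_n(X,\{t\})+O(1)\\&\le n\,\tau\big(HF(L_0,L_1;t)\big)+O(1).\end{aligned}$$
Divide by $n$ and let $n\to\infty$. ∎

## 5. Proof of Theorem D

### 5.1. Diagrams

Take a balanced Heegaard diagram for the exterior of $B$, with one meridional suture added for each arc. Cap the new boundary circles by discs with centres $z_j$. This gives a diagram $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ for $(Y,\gamma)$ in which $B$ consists of the vertical arcs through the $z_j$. Stabilize so that there are $d\ge2$ curves of each kind. From now on, $\Sigma$ denotes the interior of the surface.

Let $\pi:\tilde\Sigma\to\Sigma$ be the induced cover, branched at the $z_j$. Each curve bounds a disc in $Y\setminus B$, so it lifts to $p$ disjoint curves. The lifts form a diagram for $(\tilde Y,\tilde\gamma)$. Put
$$M=\mathrm{Sym}^{pd}(\tilde\Sigma),\qquad L_0=\mathbb T_{\tilde\alpha},\qquad L_1=\mathbb T_{\tilde\beta}.$$

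Give $\Sigma$ the complex structure of a smooth affine curve, and lift it to $\tilde\Sigma$. Pullback of divisors embeds $F=\mathrm{Sym}^d(\Sigma)$ as a component of $M^G$. Near a branch point, this is the statement that the rotation-invariant monic polynomials of degree divisible by $p$ are the monic polynomials in $y^p$. The fixed Lagrangians are $\ell_0=\mathbb T_\alpha$ and $\ell_1=\mathbb T_\beta$.

Components of the path spaces correspond to $\mathrm{Spin}^c$ structures. The inclusion $F\subset M$ therefore defines the lifting map $\mathfrak s\mapsto\tilde{\mathfrak s}$. It sends the class of a generator to the class of its full preimage.

### 5.2. Symplectic forms

We follow the approach of Perutz [Pe]. Embed $\Sigma$ as a closed algebraic curve in affine space. Let $\phi$ be the squared norm and let $\theta_\Sigma=-d\phi\circ j$, where $j$ is the complex structure.

The $\alpha_i$ are linearly independent in $H_1(\Sigma;\mathbb R)$. So there is a closed form $\eta$ with $\int_{\alpha_i}\eta=-\int_{\alpha_i}\theta_\Sigma$ for all $i$. We may take $\eta$ to vanish near the branch points and to be a multiple of the angular form near each puncture. Its symplectically dual vector field is bounded, hence complete. The time-one flow makes all the $\alpha_i$ exact without crossing a branch point.

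Treat the $\beta_i$ in the same way, and restore transversality by a small exact perturbation. Every periodic domain, upstairs or downstairs, now has signed area zero. Hence both diagrams are admissible.

Perturb $\pi^*\phi$ near the ramification points to an invariant strictly subharmonic function $\tilde\phi$. The function $\sum_i\tilde\phi(y_i)$ on $M$ is continuous, exhausting and strictly plurisubharmonic. It is smooth off the diagonal.

Richberg's theorem [CE, §3.2] approximates such a function uniformly by a smooth strictly plurisubharmonic one, without changing it on a given compact set near which it is already smooth. Take this set to be an invariant neighbourhood of $L_0\cup L_1$, and average the result over $G$.

This makes $(M,L_0,L_1)$, with the Lie group spin structures, a $G$-pair. The Kähler forms on $M$ and $F$ are of product type near the tori. The two Lagrangian Floer groups are therefore $SFH(\tilde Y,\tilde\gamma)$ and $SFH(Y,\gamma)$; see [Pe, Ju, AM].

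### 5.3. The normal bundle

Let $\Omega$ and $\tilde\Omega$ be the canonical bundles of $\Sigma$ and $\tilde\Sigma$. At a divisor $D\in F$,
$$T_D^*F=H^0(\Omega|_D),\qquad T_D^*M=H^0(\tilde\Omega|_{\pi^*D})=H^0\big((\pi_*\tilde\Omega)|_D\big).$$

The bundle $\pi_*\tilde\Omega$ splits into eigen-line-bundles, one for each character $\chi$ of $G$. The invariant one is $\Omega$. Every holomorphic line bundle on an open Riemann surface is trivial. So there are meromorphic functions $f_\chi$ on $\tilde\Sigma$, with $f_1=1$ and $f_\chi(gy)=\chi(g)f_\chi(y)$, such that
$$\Omega\otimes\mathbb C^G\longrightarrow\pi_*\tilde\Omega,\qquad \xi\otimes\chi\longmapsto f_\chi\,\pi^*\xi$$
is an isomorphism. Here $\mathbb C^G$ denotes the functions on $G$. Taking sections over $D$ gives an isomorphism of $G$-bundles
$$\Xi:T^*F\otimes\mathbb C^G\longrightarrow T^*M|_F.$$

The function $f_\chi^p$ descends to $\Sigma$ and has no zeros or poles away from the $z_j$. Near a ramification point, choose a coordinate $y$ in which $\pi(y)=y^p$. The $\chi$-eigenbundle is generated by $y^{u-1}dy$ for some $1\le u\le p$, so $f_\chi^p$ has order $u-p$ at $z_j$. This order depends only on $\chi$ and the monodromy around $z_j$.

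Choose a lift $\tilde\alpha_i$ of each $\alpha_i$. For $x_i\in\alpha_i$, let $\tilde x_i\in\tilde\alpha_i$ be its lift. Parametrizations of the curves give translation-invariant coframes of $\mathbb T_\alpha$ and $\mathbb T_{\tilde\alpha}$. These trivialize both the source and the target of $\Xi$ over $\mathbb T_\alpha$ as $\mathbb C^d\otimes\mathbb C^G$. In these trivializations, the $\chi$-part of $\Xi$ is
$$\operatorname{diag}\big(f_\chi(\tilde x_1),\dots,f_\chi(\tilde x_d)\big).\tag{4}$$
The same description holds over $\mathbb T_\beta$.

Let $w_\chi(\alpha_i)\in\mathbb Z$ be the winding number of $f_\chi$ along $\tilde\alpha_i$. It equals $1/p$ times the winding number of $f_\chi^p$ along $\alpha_i$. Define $w_\chi(\beta_i)$ similarly, and extend linearly to formal sums of the curves.

Any relation among the curves in $H_1(\Sigma)$ is the boundary of a periodic domain $P$. The argument principle gives
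$$p\,w_\chi(\partial P)=\sum_j\operatorname{ord}_{z_j}(f_\chi^p)\,n_{z_j}(P).$$
Group the terms by monodromy. The sum of $n_{z_j}(P)$ over the points with monodromy $g$ is the intersection number of $B_g$ with the class of $P$ in $H_2(Y)$. By hypothesis this is zero.

Hence $w_\chi$ is the restriction of a class
$$c_\chi\in H^1(\Sigma;\mathbb Q)=H^1(F;\mathbb Q).$$
Let $q:\hat F\to F$ be the finite regular cover corresponding to the subgroup of $\pi_1(F)$ on which all the $c_\chi$ are integral. It is trivial over both tori. Choose maps $g_\chi:\hat F\to S^1$ representing $q^*c_\chi$, with $g_1=1$.

Stabilize $q^*\Xi$ by the automorphism of the trivial bundle $\mathbb C^G$ that multiplies the $\chi$-part by $g_\chi^{-1}$. Over any lift of either torus, (4) becomes
$$\operatorname{diag}\big(f_\chi(\tilde x_1),\dots,f_\chi(\tilde x_d),\,g_\chi^{-1}\big).$$
A diagonal map into $GL_{d+1}(\mathbb C)$ is homotopic to $\operatorname{diag}(\det,1,\dots,1)$. Here the determinant has winding number zero along every loop in the torus. So the map is homotopic to the constant identity matrix.

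Over each lifted torus, the stabilized isomorphism is thus equivariantly homotopic to the one that matches the translation-invariant coframes. That isomorphism matches the real subbundles and the Lie group spin structures. Dualizing and taking the non-invariant part verifies the hypothesis of Theorem 6 with $r=1$. This proves Theorem D. ∎

## 6. Closed manifolds and knots

We use three standard facts about multi-pointed diagrams. See [OS, MOS], and see [AM, §7] and [Sa] for the signs.

**(F1)** Adding a free basepoint, that is, removing another ball, tensors the Floer homology with $k^2$ in each $\mathrm{Spin}^c$ structure.

**(F2)** Adding a pair of basepoints on a knot in $S^3$ multiplies the symmetrized Alexander-graded dimension by $t^{1/2}+t^{-1/2}$.

**(F3)** Suppose the $\alpha$-curves cut the closed surface into at least two regions. Count strips with multiplicative weights, allowing them to cross basepoints. The boundary degenerations then give
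$$\partial^2=\pm\Big(\sum_{R_\alpha}\mathrm{wt}(R_\alpha)-\sum_{R_\beta}\mathrm{wt}(R_\beta)\Big),$$
where $R_\alpha$ and $R_\beta$ range over the components of the complements of $\boldsymbol\alpha$ and $\boldsymbol\beta$.

### 6.1. A free orbit of basepoints

When a basepoint lifts to $p$ basepoints, (F1) or (F2) introduces a factor $2^{p-1}$. The next lemma shows that $\tau$ sees at most a factor $p$. Its operators are versions of the basepoint maps of Sarkar and Zemke; see [Ze].

**Lemma 7.** *Let $C$ be a finitely generated free $\mathbb Z/2$-graded complex over $k[[U_1,\dots,U_p]]$, with indices taken mod $p$. Let $H=H(C/(U_1,\dots,U_p))$. Suppose that:*

- *each $U_j-U_{j+1}$ is null-homotopic;*
- *$G$ acts on $H$, and a generator is induced by a chain map of $C$ that is semilinear for $U_j\mapsto U_{j+1}$.*

*Then $\tau(H)\le p\,2^{1-p}\dim H$.*

*Suppose moreover that $H=\bigoplus H_m$ has an invariant grading in which the coefficient of each $U_i$ in $\partial$ has degree one. Then, coefficientwise,*
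$$\sum_m\tau(H_m)t^m\le\frac{1+t+\dots+t^{p-1}}{(1+t)^{p-1}}\sum_m\dim H_m\,t^m.$$

*Proof.* Write $\partial=\partial_0+\sum U_i\Phi_i+\cdots$, and let $\Psi_j$ be the constant term of a null-homotopy of $U_j-U_{j+1}$. Comparing coefficients shows that these operators act on $H$. It also shows that $G$ permutes the $\Phi_i$ cyclically, and that on $H$,
$$\Phi_i^2=0,\qquad\Phi_i\Phi_j+\Phi_j\Phi_i=0,\qquad\Phi_i\Psi_j+\Psi_j\Phi_i=\delta_{ij}-\delta_{i,j+1}.$$

The operator $\nu=\sum\Phi_i$ is $G$-invariant, squares to zero, and anticommutes with every $\Phi_i$ and $\Psi_j$. Let $P=k[G]/k\cdot\sum_g g$. Then $\ker\nu$ and $H/\ker\nu$ are $G$-equivariant modules over the exterior algebra $\Lambda^*P$, and the $\Psi_j$ act on both.

Both modules are free over $\Lambda^*P$. To see this, choose a basis $e_1,\dots,e_{p-1}$ of $P$, and linear combinations $e_j^*$ of the $\Psi$'s with $e_ie_j^*+e_j^*e_i=\delta_{ij}$. On either module, $\ker e_1=\operatorname{im}e_1$ has half the dimension. It is preserved by $e_i$ and $e_i^*$ for $i>1$. By induction, the rank of $e_{p-1}\cdots e_1$ is $2^{1-p}$ times the dimension. This rank is the number of free summands, so the module is free.

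Filter both modules by powers of the augmentation ideal of $\Lambda^*P$. We obtain an invariant filtration of $H$ with associated graded $\Lambda^*P\otimes Q$, for some $G$-module $Q$.

For $0<i<p$, the middle term of
$$0\to\Lambda^{i-1}P\to\Lambda^ik[G]\to\Lambda^iP\to0$$
is free over $k[G]$. Tensoring with $Q$ and taking group homology gives
$$\tau(\Lambda^iP\otimes Q)=\tau(Q)\le\dim Q\qquad(0\le i\le p-1).$$
Since $\dim H=2^{p-1}\dim Q$, subadditivity proves the first claim. In the graded case all these constructions are homogeneous, and $\Lambda^iP$ has degree $i$. The same argument in each degree proves the second claim. ∎

The lemma applies in two situations. In both, $C$ is defined by giving weights $U_1,\dots,U_p$ to a free orbit of basepoints $w_1,\dots,w_p$. Admissibility makes each coefficient a finite count. The semilinear map is pushforward followed by continuation.

*Basepoints on a knot.* Suppose $w_1,z_1,\dots,w_p,z_p$ occur in cyclic order along a knot rotated by $G$. Give $z_j$ weight $V_j$, and block any other punctures. By (F3),
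$$\partial^2=\pm\sum_j V_j(U_j-U_{j+1}).$$
Let $C$ be obtained by setting all $V_j=0$. The coefficient of $V_j$ in $\partial$ is then, up to sign, the required null-homotopy.

*Free basepoints.* Choose a generic arc from $w_j$ to $w_{j+1}$. Give each strip the additional weight $V^u$, where $u$ is the intersection number of its $\alpha$-boundary with the arc. For a suitable orientation of the arc, (F3) gives
$$\partial^2=\pm\big((V-1)U_j+(V^{-1}-1)U_{j+1}\big).$$
Differentiating at $V=1$ gives the null-homotopy.

### 6.2. Proof of Theorem A

(a) Suppose $B$ has $l$ components. Remove from $Y$ a small ball centred on each component, and put an equatorial suture on each boundary sphere. Label the hemispheres so that the remaining arcs run from $R_-$ to $R_+$. The arcs of each $B_g$ have total intersection number zero with every closed oriented surface. So Theorem D applies.

Each ball has connected preimage. By (F1), the sutured groups upstairs and downstairs are both $2^{l-1}$ copies of the corresponding $\widehat{HF}$. Cancel this factor.

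(b) Remove one ball from $Y$ and its $p$ preimages from $\tilde Y$. By (F1), the sutured group $H$ upstairs has dimension $2^{p-1}\dim\widehat{HF}(\tilde Y)$. Theorem D and Lemma 7 give
$$\dim\widehat{HF}(Y)\le\tau(H)\le p\dim\widehat{HF}(\tilde Y).\qquad∎$$

### 6.3. Proof of Corollary B

(a) We may assume that $\Gamma$ is nontrivial and acts faithfully. Choose a central subgroup $G\cong\mathbb Z/p$. Then $Y/G$ is a rational homology sphere, and $\Gamma/G$ acts smoothly on it for the standard smooth structure.

Each $\widehat{HF}(Y/G,\mathfrak s)$ has dimension at most that of some $\widehat{HF}(Y,\mathfrak t)$, which is one. If $G$ has fixed points, this is Theorem A(a). If $G$ acts freely, it is the inequality $\dim\widehat{HF}(Y/G,\mathfrak s)\le\dim\widehat{HF}(Y,\pi^*\mathfrak s)$ of [LM]. So $Y/G$ is an $\mathbb F_p$-L-space. Conclude by induction on $|\Gamma|$.

(b) The cover $\Sigma_{pn}(K)\to\Sigma_n(K)$ is branched along the lift of $K$. This knot bounds a lift of a Seifert surface, so Theorem A(a) applies. ∎

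### 6.4. Proof of Theorem C

In the freely periodic case, apply Theorem D to the exterior of $K$, with $B=\emptyset$. The two meridional sutures lift to $2p$ meridional sutures. Then (F2) and Lemma 7 give the claim.

In the periodic case, let $A$ be the axis downstairs and $\tilde A$ its preimage. Let $Y$ be the exterior of $K$ with a ball centred on $A$ removed. Let $B$ be the remaining arc of $A$. The group $H_2(Y;\mathbb Q)$ is generated by the boundary sphere, which contains both ends of $B$. So Theorem D applies. Let $H$ be the sutured group upstairs.

With the branch point marked, the diagrams of §5.1 are diagrams for the links $K\cup A$ and $\tilde K\cup\tilde A$. The second has $p$ pairs of basepoints on $\tilde K$. Let $a$ and $\tilde a$ be the Alexander gradings belonging to $K$ and $\tilde K$ in these link diagrams. They record the $\mathrm{Spin}^c$ structures on $Y$ and $\tilde Y$. Normalize the gradings so that the two-variable Euler characteristics $\chi(t,s)$ and $\tilde\chi(t,s)$ are symmetric up to sign.

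We first show that
$$\tilde a(\pi^*x)=p\,a(x)\tag{5}$$
for every generator $x$. Lifting domains shows that $\tilde a(\pi^*x)-p\,a(x)$ is a constant $c$, and that the axis gradings differ by a constant $c'$. Non-fixed generators occur in orbits of size $p$ with equal gradings. Hence
$$\tilde\chi(t,s)\equiv\pm t^cs^{c'}\chi(t^p,s)\pmod p.$$
By [OS],
$$\chi(t,s)=\pm(t^{1/2}-t^{-1/2})(s^{1/2}-s^{-1/2})\Delta_{K\cup A}(t,s).$$
This is nonzero mod $p$, because $\Delta_{K\cup A}(1,1)=\pm\lambda$, and $p\nmid\lambda$ since $\tilde K$ is connected. Symmetry forces $c=0$, which proves (5).

Forgetting one basepoint of the axis shifts the other Alexander grading by half the linking number [OS, §7]. Both links have the same linking number. Orient $K$ so that the link gradings exceed the symmetrized knot gradings by $\lambda/2$.

By (F1), the sutured group downstairs has dimension $2\dim\widehat{HFK}(K,i)$ in grading $a=i+\lambda/2$. By (F1) and (F2),
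$$\sum_m\dim H_m\,t^m=2\,t^{(\lambda-p+1)/2}(1+t)^{p-1}\sum_u\dim\widehat{HFK}(\tilde K,u)\,t^u.$$
Theorem D, equation (5) and Lemma 7 now give
$$2\dim\widehat{HFK}(K,i)\le\tau\big(H_{pi+p\lambda/2}\big)\le2\sum_{j=0}^{p-1}\dim\widehat{HFK}\Big(\tilde K,\;pi+\tfrac{(p-1)(\lambda-1)}2+j\Big).$$
The ranges of gradings on the right are disjoint for different $i$. Summing over $i$ gives the total inequality. ∎

**Remark 8.** Some homological condition is needed for the $\mathrm{Spin}^c$-refined inequality in Theorem A(a). Consider the double cover $S^1\times T^2\to S^1\times S^2$, with its four branch circles oriented in parallel. The torsion structure $\mathfrak s$ downstairs has $\dim\widehat{HF}=2$. Represent it by a vector field tangent to the branch locus, and lift this field. Riemann–Hurwitz gives $\langle c_1(\tilde{\mathfrak s}),[T^2]\rangle=\pm4$. So $\widehat{HF}(T^3,\tilde{\mathfrak s})=0$ by the adjunction inequality. We do not know whether the inequality of total dimensions holds for every nonempty branch locus.
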